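\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{rmq}{\textit{Remark}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{table}{subsection}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sL}{\mathsf L}
\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\eps}{\varepsilon}
\newcommand{\df}[1]{\textbf{\emph{#1}}}

\begin{document}

\title[Monodromy of Hyperplane Sections]
{The Monodromy Group of Hyperplane Sections in Large Projective Embeddings}
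\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The hyperplane sections of a projective manifold of odd dimension have a monodromy group which is finite or Zariski dense in an orthogonal group. Its arithmeticity has been known for special manifolds and for line bundles separating many jets. We determine this group for every smooth projective threefold and every very ample line bundle with more than $560$ sections. It consists of all isometries of the vanishing lattice which have spinor norm $1$ and act trivially on the discriminant group, and so it is never thin. The same result holds in all odd dimensions, with a bound depending only on the dimension, under mild restrictions on the subvarieties of small span through a general point.
\par
\noindent MSC Class: 14D05; 32S30; 14C20
\end{abstract}

\maketitle

\section*{Introduction}

The monodromy group of a family of algebraic varieties governs the Picard lattice of its general member and enters in the definition of its period map. P.~Griffiths and W.~Schmid \cite{GS} raised the possibility that such groups are arithmetic. In general they are not. Counterexamples were found by P.~Deligne and G.~Mostow \cite{DM}, and there are thin groups, i.e.\ Zariski dense subgroups of infinite index, among the monodromy groups of hypergeometric families \cite{BT,FMS}.

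Here we study the question for the family in which monodromy was first used systematically, that of the hyperplane sections of a projective manifold.

\subsection*{1}
Let $Y$ be a projective manifold, $L$ a very ample line bundle and $X\in|L|$ a smooth member. The vanishing cycles span a lattice $V$ in the middle homology of $X$, on which the monodromy group $\Gamma$ acts. By Deligne \cite[\S4.4]{De}, $\Gamma$ is finite or Zariski dense in the isometry group of $V$. For $\dim X$ odd, the results of W.~Janssen \cite{Ja} show that $\Gamma$ is arithmetic as soon as two vanishing cycles have intersection number $1$.

For $\dim X$ even, $\Gamma$ is a reflection group and no condition this weak suffices for such groups: most indefinite Weyl groups are thin. The available tool is a criterion of W.~Ebeling \cite{Eb1,Eb2}, which applies once some member of the family has an exceptional unimodal singularity. In this way A.~Beauville \cite{Be} and Ebeling determined the monodromy of hypersurfaces and complete intersections. Ebeling's criterion is also used for elliptic surfaces in \cite{Lo}, for Horikawa surfaces in \cite{AAK}, and by G.~Pearlstein and C.~Peters \cite{PP} for four families of surfaces in weighted projective space.

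For arbitrary $Y$ the required singular member exists if $L$ separates enough jets. A very ample bundle need not do so, however many sections it has. For instance, if $Y\subset\bP^1\times\bP^3$ is a smooth ample divisor, none of the bundles $\cO_Y(k,1)$ separates $2$-jets at a general point.

\subsection*{2}
Our main result is that for threefolds the number of sections is all that matters. The group $O^{\#-}(V)$, defined at the end of this introduction, has finite index in $O(V)$ and always contains $\Gamma$.

\begin{thm*}[=Theorem~\ref{thm:three}]
Let $Y$ be a smooth projective threefold and $L$ a very ample line bundle with $h^0(L)>560$. Then $\Gamma=O^{\#-}(V)$. In particular, $\Gamma$ is arithmetic.
\end{thm*}

Nothing is assumed about the Kodaira dimension, the Picard number or the fundamental group of $Y$, nor about the divisibility or the local positivity of $L$. The group is finite precisely when $h^0(K_Y+L)=0$. These pairs $(Y,L)$ were classified by A.~Sommese, and their relation to monodromy is explained by S.~Lvovski \cite{Lv}. The new content of the theorem concerns all other pairs. For these it also identifies the vanishing cycles.

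\begin{cor*}[=Corollary~\ref{cor:roots}]
If moreover $h^0(K_Y+L)>0$, every $v\in V$ with $v\cdot v=-2$ and $v\cdot V=\bZ$ is a vanishing cycle, and so is the class of a Lagrangian sphere in $X$.
\end{cor*}

\subsection*{3}
Most of the proof works in every odd dimension and gives the following.

\begin{thm*}[=Theorem~\ref{thm:general}]
Let $Y$ be a projective manifold of odd dimension $m\ge3$ and $L$ a very ample line bundle with $h^0(L)>\binom{5m+1}{m}$. Suppose that $Y$ is not covered by lines and that one of the following conditions holds:
\begin{enumerate}
\item $Y$ has Picard number $1$;
\item $Y$ is covered neither by conics nor by surfaces contained in $3$-planes.
\end{enumerate}
Then $\Gamma=O^{\#-}(V)$, and this group is infinite.
\end{thm*}

\subsection*{4}
A section of high multiplicity at a general point may well be singular along a subvariety, and its singularities cannot be made isolated at will inside $|L|$. We therefore extract Ebeling's configuration from non-isolated singularities.

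The differentiation technique of L.~Ein, O.~K\"uchle and R.~Lazarsfeld \cite{EKL} (see also \cite{Na}) leads to two cases. In the first, a section has high multiplicity along a component of its singular locus of codimension $\ge2$. Perturbing it by a hyperplane tangent to that component, in the spirit of the Iomdin--L\^e method, gives the vanishing cycles of $x^4+y^5$ (Section~\ref{sec:mult}). In the second, a section contains a moving divisor $D$ at least seven times. We then get the vanishing cycles of $x^3+y^7$, provided that the hyperplane sections of $D$ exhibit a cusp, possibly in a non-local form (Section~\ref{sec:limits}). As $D$ may be singular, this requires a study of the hyperplanes with degenerate contact to $D$ (Section~\ref{sec:div}).

\begin{rmq}
We have not tried to optimize the constants. Linear systems below these bounds are left open. This includes the four families of \cite{PP}, whose ambient spaces are moreover singular. In dimension $\ge5$ we also leave open the manifolds excluded in the second theorem. We know of no smooth $Y$ for which $\Gamma$ is thin.
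\end{rmq}

\subsection*{Conventions and Notation}
{\small
\begin{itemize}
\item $Y$ is a connected complex projective manifold of odd dimension $m\ge3$, embedded by $\sL=H^0(Y,L)$. Elements of $\sL$ are called linear forms. Degrees and linear spans refer to this embedding. Subvarieties are irreducible. A variety is \df{covered} by subvarieties of some kind if one of them passes through its general point.
\item A \df{root} of a lattice is a vector $r$ with $r\cdot r=-2$, and $W(\Delta)$ is the group generated by the reflections in a set of roots $\Delta$. The hyperbolic plane is denoted $U$.
\item For a non-degenerate lattice $V$, the group $O^{\#-}(V)$ consists of the isometries which act trivially on $V^*/V$ and have real spinor norm $1$, i.e.\ preserve the orientation of the maximal positive subspaces of $V\otimes\bR$.
\item Let $S$ be a non-linear subvariety with span $\bP^r$. The manifold $\cN_S$, of dimension $r-1$, consists of the pairs $(x,H)$ with $x$ a smooth point of $S$ and $H\subset\bP^r$ a hyperplane tangent at $x$. Let $\pi:\cN_S\to\check\bP^r$ be the second projection. The kernel of $d\pi$ at $(x,H)$ is the kernel of the Hessian of $H|_S$ at $x$. If $S$ is not covered by lines, the general Hessian is non-degenerate and $\pi$ is birational onto a hypersurface \cite[Ch.~1]{GKZ}. The determinant of the Hessian then defines the \df{Hessian divisor} in $\cN_S$.
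\end{itemize}
}

\section{Vanishing lattices}

\subsection{Generalities}
Let $X\in|L|$ be smooth. The vanishing cycles of a Lefschetz pencil through $X$, taken along all paths, form a subset $\Delta$ of $H_{m-1}(X,\bZ)/\text{torsion}$. We multiply all intersection forms by $(-1)^{(m+1)/2}$, so that $\Delta$ consists of roots. The span $V$ of $\Delta$ is the \df{vanishing lattice}. By classical Lefschetz theory \cite{La}, $V$ is non-degenerate and $V\otimes\bQ$ is the orthogonal complement of the classes coming from $Y$. The set $\Delta$ does not depend on the pencil, $\Gamma=W(\Delta)$, and $\Delta$ is empty or a single $\Gamma$-orbit.

\begin{definition}
A set of roots in a possibly degenerate lattice is \df{complete} if it contains all the roots of some sublattice isometric to $U\oplus U\oplus A_2(-1)$.
\end{definition}

\begin{theorem}[Ebeling \cite{Eb1}, {\cite[Ch.~5]{Eb2}}; see {\cite[Thm.~33]{Eb3}}]\label{thm:ebeling}
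\leavevmode
\begin{enumerate}
\item Let $V$ be a non-degenerate lattice spanned by a complete set of roots $\Delta$ which is a single $W(\Delta)$-orbit. Then $W(\Delta)=O^{\#-}(V)$ and
\[
\Delta=\{v\in V\mid v\cdot v=-2,\ v\cdot V=\bZ\}.
\]
\item The vanishing cycles of an exceptional unimodal singularity in an odd number of variables form a complete set in its Milnor lattice.
\end{enumerate}
\end{theorem}

So our aim is to show that $\Delta$ is complete. We use the three singularities of Table~\ref{tab:sing}. Squares of further variables and terms of higher weight may be added to the normal forms.

\begin{table}[ht]
\caption{The exceptional singularities which occur}\label{tab:sing}
\begin{tabular}{|c|c|c|}
\hline
Type & Normal form & Comes from\\
\hline
$U_{12}$ & $x^3+y^3+z^4$ & a point of multiplicity $\ge4$\\
$W_{12}$ & $x^4+y^5$ & multiplicity $\ge5$ in codimension $\ge2$\\
$E_{12}$ & $x^3+y^7$ & a divisor of multiplicity $\ge7$\\
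\hline
\end{tabular}
\end{table}

\subsection{Tubes}
We need Picard--Lefschetz theory on domains more general than Milnor balls.

\begin{definition}
Let $B\subset\bC^m$ be a compact domain with smooth boundary, or a product of two such domains. Let $\Theta\subset\bC$ be a closed topological disc with smooth boundary, and let $F$ be holomorphic near $B$. The triple $(F,B,\Theta)$ is a \df{tube} if
\begin{enumerate}
\item $F$ has no critical point in $B\cap F^{-1}(\partial\Theta)$;
\item the restriction of $F$ to each boundary stratum of $B$ is a submersion at all points which map to $\Theta$.
\end{enumerate}
\end{definition}

These conditions are open. The critical points in $B\cap F^{-1}(\Theta)$ form a compact analytic subset of the interior and so are finite in number. After a small perturbation they are non-degenerate and have distinct values. The cycles which vanish along paths in $\Theta$ then form a set of roots in $H_{m-1}(B\cap F^{-1}(t),\bZ)/\text{torsion}$, where $t\in\partial\Theta$. The tube is called \df{complete} if this set is.

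\begin{lemma}\label{lem:tube}
\leavevmode
\begin{enumerate}
\item Completeness does not depend on the perturbation, and it is preserved in connected continuous families of tubes.
\item A tube which contains an exceptional unimodal critical point is complete.
\item Suppose that a neighborhood of $B$ is embedded in $Y$ and that $F=s_1/s_0$ with $s_0,s_1\in\sL$. If the tube is complete, so is $\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Ehresmann's theorem the non-singular fibers form a locally trivial bundle, also in the presence of parameters. Two small perturbations as above lie on a complex line of perturbations, whose bad members form a discrete set. This gives (1).

The Milnor fiber of a critical point embeds in the fiber of the tube, and its vanishing cycles are vanishing cycles of the tube. So (2) follows from Theorem~\ref{thm:ebeling}.

For (3), move $s_0,s_1$ slightly so that they span a Lefschetz pencil. The fiber of the tube embeds in a smooth member. This embedding preserves intersection numbers and sends vanishing cycles into $\Delta$. It is injective on $U\oplus U\oplus A_2(-1)$ since that lattice is non-degenerate.
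\end{proof}

\section{Limits of linear functions}\label{sec:limits}

\subsection{Realizable functions}
A \df{box} is a product of simply connected domains in $\bC$.

\begin{definition}
Let $M\subset Y$ be a smooth locally closed subvariety. A holomorphic function $\varphi$ on a box $\Omega\subset\bC^{\dim M}$ is \df{realizable on $M$} if the following holds. For every relatively compact box $\Omega'\subset\Omega$ and every $\eta>0$ there are an open embedding $\iota:\Omega'\to M$ and $s_0,s_1\in\sL$, with $s_0$ nowhere zero on the image, such that $|\iota^*(s_1/s_0)-\varphi|<\eta$.
\end{definition}

By Lemma~\ref{lem:tube}, $\Delta$ is complete as soon as a function realizable on $Y$ has a complete tube.

Let $S\subset M$ be a smooth locally closed subvariety and let $k\ge2$. We say that $f\in\sL$ has \df{transversal type $A_{k-1}$} along $S$ if near each point of $S$ there are coordinates $(u,w_1,\dots,w_l,z)$ on $M$ and a trivialization of $L$ in which $S=\{u=w=0\}$ and $f=u^k+\sum w_i^2$. Here $l=0$ is allowed.

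\begin{lemma}\label{lem:susp}
In this situation, if $\varphi(z)$ is realizable on $S$, then $u^k+\sum w_i^2+\varphi(z)$, with $(u,w)\in\bC^{l+1}$, is realizable on $M$.
\end{lemma}

\begin{proof}
Choose an approximation $\iota^*(s_1/s_0)$ of $\varphi$ on a box $\Omega'$ slightly larger than needed, and identify $\Omega'$ with its image. It is a Stein submanifold, so a neighborhood of it in $M$ is isomorphic to a neighborhood of the zero section of its normal bundle. It is also contractible. Hence vector bundles on it are trivial, also when they carry a non-degenerate quadratic form, and units have roots of all orders. See \cite{Fo} for these facts.

So there are fiber coordinates $(u,w)$ in which the Hessian of $f/s_0$ along $\Omega'$ is that of $u^k+\sum w_i^2$. For fixed $z$ and small $u$, the function $f/s_0$ of $w$ has a unique critical point near $0$, which we translate to $w=0$. Give $u$ weight $2$ and the $w_i$ weight $k$. After multiplying $u$ by a unit we have
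\[
f/s_0=u^k+\sum w_i^2+\text{terms of higher weight}.
\]
As $\eps\to0$, the value of $(\eps^{-2k}f+s_1)/s_0$ at $(\eps^2u,\eps^kw,z)$ converges locally uniformly to $u^k+\sum w_i^2+\iota^*(s_1/s_0)$.
\end{proof}

\subsection{Cuspidal subvarieties}
By a \df{triple cover} we mean a proper holomorphic map $q:G\to G'$ of degree $3$ between simply connected domains in $\bC$.

\begin{definition}
A subvariety $S\subset Y$ of dimension $n\ge1$ is \df{cuspidal} if on every dense Zariski open subset of its smooth locus one can realize a function of one of the following two kinds:
\begin{enumerate}
\item[(a)] a function with an isolated degenerate critical point;
\item[(b)] $q(z)+w_1^2+\dots+w_{n-1}^2$ on $G\times\bC^{n-1}$, where $q:G\to G'$ is a triple cover.
\end{enumerate}
\end{definition}

Kind (b) is needed because the actual cusps may all lie outside the given open set.

\begin{proposition}\label{prop:cusp}
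Let $D\subset Y$ be a cuspidal prime divisor. If a non-zero $f\in\sL$ vanishes to order $k\ge7$ along $D$, then $\Delta$ is complete.
\end{proposition}

\begin{proof}
Along a dense open subset of $D$ the form $f$ has transversal type $A_{k-1}$. By Lemma~\ref{lem:susp}, $u^k+\varphi$ is realizable on $Y$ for some $\varphi$ of kind (a) or (b). We show that this function has a complete tube.

For kind (a), take a Milnor tube at the critical point. Choose coordinates in which $\partial/\partial z_1$ lies in the kernel of the Hessian of $\varphi$. Adding a small general multiple of $u^7+z_1^3+z_2^2+\dots+z_{m-1}^2$ produces a critical point of type $E_{12}$. So the tube is complete.

For kind (b), observe that a connected triple cover of $G'$ with total ramification $2$ is determined up to isomorphism by its critical values. We may therefore assume that $q$ is a cubic polynomial and $G=q^{-1}(G')$. Choose closed discs $\Theta,\Theta'\subset G'$ such that $\Theta$ lies in the interior of $\Theta'$ and the critical values of $q$ lie in the interior of $\Theta$.

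Put $g=u^k+\sum w_i^2$. Its zero fiber is transverse to the unit sphere. Dilating the unit ball with the weights of $g$, we find a domain $B'$ such that $g|_{\partial B'}$ is a submersion over all differences $t-t'$ with $t\in\Theta$, $t'\in\Theta'$. We claim that
\[
(q+g,\ q^{-1}(\Theta')\times B',\ \Theta)
\]
is a tube. On the strata lying over $\partial B'$ this follows from the choice of $B'$. At a point of the remaining face with $q+g\in\Theta$ we have $q\in\partial\Theta'$, so $g\ne0$ and $dg\ne0$. Finally, the critical values of $q+g$ are those of $q$.

Now deform the cubic polynomial $q$, keeping its critical values in the interior of $\Theta$, until they coincide. This is a continuous family of tubes. The last one contains a critical point $z^3+u^k+\sum w_i^2$ and is complete by the argument for kind (a).
\end{proof}

\subsection{Curves and smooth surfaces}

\begin{lemma}\label{lem:triple}
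Let $\psi$ be a proper holomorphic map of degree $\ge3$ from a connected Riemann surface to a disc or to $\bC$. Assume that it has finitely many critical points, all simple and with distinct values. Then $\psi$ restricts to a triple cover on some relatively compact disc.
\end{lemma}

\begin{proof}
Join a base point to the critical values by paths which are disjoint apart from the base point. The associated transpositions generate a transitive group on at least three letters, so two of them have exactly one letter in common. Over a thin neighborhood of the two corresponding paths, $\psi$ has a component of degree $3$ with two branch points. This component is a disc.
\end{proof}

\begin{lemma}\label{lem:curve}
Every curve $C\subset Y$ of degree $\ge3$ is cuspidal.
\end{lemma}

\begin{proof}
At some point of the normalization there are linear forms vanishing to orders $0<a<b$ with $b\ge3$. This is clear if $C$ is not planar, and it follows from Pl\"ucker's formula for the flexes and singular branches if $C$ is planar.

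Let $z$ be a local coordinate at this point and replace it by $\eps z$. We obtain quotients of linear forms converging locally uniformly on $\bC^*$ to
\[
\psi=(1+z^b)/z^a.
\]
For small $\eps$, a given compact annulus is mapped into any prescribed dense open subset of $C$.

The map $\psi:\bC^*\to\bC$ is proper of degree $b$ and its critical points are simple. Over a large disc, a nearby quotient $s_1/s_0$ thus defines a connected cover of degree $b$ with simple critical points. For general $s_0,s_1$ the critical values are distinct, because $\cN_C$ is birational to the dual hypersurface. Lemma~\ref{lem:triple} gives a function of kind (b).
\end{proof}

\begin{lemma}\label{lem:surface}
Let $D\subset Y$ be a smooth projective surface which is not covered by lines. If $h^0(K_D+L|_D)>0$, then $D$ is cuspidal.
\end{lemma}

\begin{proof}
\textbf{Step 1.} \emph{Some component of the Hessian divisor is not contracted by $\pi$.}

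This is the classical count of the cuspidal curves in a net. Let $\bP^r$ be the span of $D$, and put $K=K_D$ and $\lambda=\pi^*\cO(1)$. The Hessian divisor has class $2(K+L+\lambda)$. The direct images of $\lambda^{r-2}$ and $\lambda^{r-1}$ on $D$ are the Chern classes $K+3L$ and $c_2(D)+2KL+3L^2$ of the bundle of $1$-jets of $L$. By Noether's formula, Riemann--Roch and Kodaira vanishing,
\begin{align*}
2(K+L+\lambda)\cdot\lambda^{r-2}
&=2(K+L)(K+3L)+2\bigl(c_2(D)+2KL+3L^2\bigr)\\
&=24\,\chi(K+L)=24\,h^0(K+L)>0.
\end{align*}
So $\pi$ is generically finite on some component $R$.

\textbf{Step 2.} \emph{Realizing a function on a given open set $D^\circ$.}

Let $(x,H)\in R$ be general. Positive dimensional fibers of $\pi$ lie in the Hessian divisor, whose support near $(x,H)$ is $R$. Hence $x$ is an isolated degenerate critical point of $H|_D$. If $R$ dominates $D$, then $x\in D^\circ$ and we have a function of kind (a).

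Otherwise $R$ is the full preimage of a curve $P\subset D$, and near $x$ the complement of $D^\circ$ is contained in $P$. Since $\pi|_R$ is immersive at $(x,H)$, the kernel of the Hessian does not meet $T_xP$ except in $0$. So the Hessian has rank $1$ and is non-zero on $T_xP$. Let $s_1$ be an equation of $H$ and let $s_0(x)\ne0$. By the Morse lemma with parameters there are coordinates $(z,w)$ with $P=\{z=0\}$ and
\[
s_1/s_0=w^2+z^b+O(z^{b+1}),\qquad b\ge3.
\]
As $L$ is very ample, there is $s_2\in\sL$ such that $s_2/s_0$ equals $z$ up to terms of order $\ge2$. The value of $(s_0+\eps^{-2b}s_1)/(\eps^{-2}s_2)$ at $(\eps^2z,\eps^bw)$ converges, locally uniformly on $\bC^*\times\bC$, to
\[
z^{-1}+z^{b-1}+w^2/z .
\]
Compact subsets of $\bC^*\times\bC$ are mapped into $D^\circ$ for small $\eps$. The function $z^{-1}+z^{b-1}$ satisfies the hypotheses of Lemma~\ref{lem:triple} on $\bC^*$, so it is a triple cover on some disc $G\subset\bC^*$. Using $w/\sqrt z$ as a coordinate on $G\times\bC$, we get a function of kind (b).
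\end{proof}

\section{Sections of high multiplicity}\label{sec:mult}

\subsection{Singular loci of codimension at least two}

\begin{proposition}\label{prop:codimtwo}
Let $\Sigma\subset Y$ be a subvariety and $0\ne f\in\sL$. Assume that near a general point of $\Sigma$ the singular locus of the divisor of $f$ equals $\Sigma$. Then $\Delta$ is complete in each of the following cases:
\begin{enumerate}
\item $\Sigma$ is a point at which $f$ has multiplicity $\ge4$;
\item $0<\dim\Sigma\le m-2$, $\Sigma$ is not covered by lines, and $f$ has multiplicity $\ge5$ along $\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $s_0\in\sL$ not vanishing identically on $\Sigma$ and write $f$ for $f/s_0$.

(1) Take a Milnor tube of $f$. Adding a small general multiple of $u_1^3+u_2^3+u_3^4+u_4^2+\dots+u_m^2$ produces a critical point of type $U_{12}$. Apply Lemma~\ref{lem:tube}.

(2) \textbf{Step 1.} \emph{A family of functions.}

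We work near a general point of $\Sigma$. There is $s\in\sL$ such that $(s/s_0)|_\Sigma$ has a non-degenerate critical point there, with value $0$. Choose coordinates $(u,z)$ with $\Sigma=\{u=0\}$ and
\[
s/s_0=Q(z)+a_1(u,z),\qquad Q=\sum z_i^2,\qquad a_1(0,z)=0 .
\]
There are at least two variables $u_i$. Put $a_0=u_1^4+u_2^5+\sum_{i\ge3}u_i^2$ and $a_\tau=(1-\tau)a_0+\tau a_1$, and consider
\[
F_\tau=\eps^{-1}f+Q+a_\tau,\qquad 0\le\tau\le1 .
\]
The function $F_1=(\eps^{-1}s_0f+s)/s_0$ is a quotient of linear forms. Since $f\in(u)^5$, the function $F_0$ has for small $\eps$ a critical point of type $W_{12}$ at the origin. By Lemma~\ref{lem:tube} it suffices to find, for small $\eps$, a pair $(B,\Theta)$ which contains this critical point and is a tube for all the $F_\tau$.

\textbf{Step 2.} \emph{Choice of the domain.}

Near the origin $df$ vanishes only on $\Sigma$. As the point is general, Thom's condition $a_f$ holds along $\Sigma$ \cite{Hi}. Together with \L ojasiewicz's inequality $|f|^\theta\le C|df|$, $\theta<1$, it gives
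\begin{equation}\label{eq:thom}
|\partial_zf|=o(|\partial_uf|),\qquad |f|=o(|\partial_uf|)\qquad\text{as } u\to0,
\end{equation}
uniformly for small $z$. In particular, near the origin $\partial_uf$ vanishes only on $\Sigma$.

Choose a small $\rho$ such that $f(\cdot,0)=0$ is transverse to the sphere $|u|=\rho$. Then choose $\delta$ so small that the same holds for $f(\cdot,z)=0$ whenever $|z|\le\delta$. Put
\[
B=\{|u|\le\rho\}\times\{|z|\le\delta\},\qquad \Theta=\{|t|\le\delta^2/2\}.
\]
On the sphere $|z|=\delta$ the function $Q$ is a submersion except where $|Q|=\delta^2$. So $Q$ satisfies the tube conditions on the ball $|z|\le\delta$ with respect to $\Theta$.

\textbf{Step 3.} \emph{Verification.}

Suppose that there are sequences $\eps\to0$, $\tau$, and $(u,z)\in B$ with $F_\tau(u,z)\in\Theta$, at which a tube condition fails. Then $f(u,z)=O(\eps)$. We have $\eps F_\tau\to f$ in the $C^1$-topology. So by the choice of $\rho$ and $\delta$, no failure occurs for $|u|=\rho$ once $\eps$ is small.

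Hence $|u|<\rho$, and the failure forces $\partial_uF_\tau=0$. Thus $\partial_uf=O(\eps)$, and so $u\to0$. By \eqref{eq:thom} both $f$ and $\partial_zf$ are $o(\eps)$. Since $a_\tau$ and $\partial_za_\tau$ vanish on $\Sigma$, along the sequence we get
\[
F_\tau=Q+o(1),\qquad\partial_zF_\tau=dQ+o(1).
\]
A limit point of the $z$ then violates a tube condition for $Q$. This contradicts Step~2.
\end{proof}

\subsection{Base loci at a general point}
For $p\in Y$ let $\sL_j(p)\subset\sL$ be the space of sections vanishing to order $\ge j$ at $p$, and let $\Bs_j(p)$ be their common zero locus. The next lemma is a form of \cite[Prop.~2.3]{EKL}. We include the short proof.

\begin{lemma}\label{lem:ekl}
Let $p$ be general and let $\Sigma$ be a component of $\Bs_j(p)$ through $p$. Then every $f\in\sL_{j+i}(p)$ has multiplicity $\ge i+1$ along $\Sigma$.
\end{lemma}

\begin{proof}
Over a dense open subset $Y_0\subset Y$ the spaces $\sL_j(p)$ and $\sL_{j+i}(p)$ form vector bundles, and the $\Bs_j(p)$ are the fibers of a closed subset of $Y_0\times Y$. For general $p$, the variety $\Sigma$ lies in a component $\cZ$ of this set which contains the diagonal.

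Extend $f$ to a local holomorphic section $p\mapsto f_p\in\sL_{j+i}(p)$ and put $\Phi(p,y)=f_p(y)$. A derivative of $\Phi$ of order $\le i$ with respect to $p$ is a local section of $\sL_j(p)$, and so it vanishes on $\cZ$. The second projection $\cZ\to Y$ is dominant. So at a general point of $\cZ$ the $p$-directions span the normal space of $\cZ$. Hence $\Phi$ vanishes to order $\ge i+1$ along $\cZ$, and we restrict to $\{p\}\times Y$.
\end{proof}

\begin{proposition}\label{prop:alt}
Assume that $Y$ is not covered by lines and that $h^0(L)>\binom{5m+1}{m}$. Then either $\Delta$ is complete, or $Y$ is covered by prime divisors $D$ for which $L-7D$ is effective.
\end{proposition}

\begin{proof}
Let $p$ be general and let $d_j$ be the dimension of $\Bs_j(p)$ at $p$. The $d_j$ do not decrease with $j$. The bound on $h^0(L)$ implies $\sL_{4m+2}(p)\ne0$, so $d_j\le m-1$ for $j\le4m+2$.

If $d_4=0$, by Bertini's theorem a general $f\in\sL_4(p)$ has an isolated singularity at $p$. Proposition~\ref{prop:codimtwo}(1) applies.

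Suppose next that $0<d_{4i}=d_{4i+4}\le m-2$ for some $i$ with $1\le i\le m-2$. A component $\Sigma$ of $\Bs_{4i}(p)$ through $p$ of dimension $d_{4i}$ is then also a component of $\Bs_{4i+4}(p)$. A general $f\in\sL_{4i+4}(p)$ is non-singular outside this base locus, and by Lemma~\ref{lem:ekl} it has multiplicity $\ge5$ along $\Sigma$. The lines of $Y$ sweep out a closed subset which does not contain $p$, so $\Sigma$ is not covered by lines. Proposition~\ref{prop:codimtwo}(2) applies.

In the remaining case $d_{4i}\ge i$ for $1\le i\le m-1$, by induction on $i$. Hence $\Bs_{4m-4}(p)$ has a divisorial component $D$ through $p$. By Lemma~\ref{lem:ekl}, a non-zero $f\in\sL_{4m+2}(p)$ vanishes to order $\ge7$ along $D$.
\end{proof}

\section{Moving divisors of multiplicity at least seven}\label{sec:div}

In this section $Y$ is not covered by lines and the second alternative of Proposition~\ref{prop:alt} holds.

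\subsection{The characteristic locus}
The divisors in question have bounded degree. So there is a family of prime divisors $D_t$, sweeping out $Y$ and parametrized by a smooth curve $T$, together with non-zero forms $f_t\in\sL$ vanishing along $D_t$ to a fixed order $k\ge7$. Let $\cD\subset T\times Y$ be the total space and $F(t,y)$ a local equation of it. Then $f_t=F^kh$, with $h$ not identically zero on $\cD$.

We fix a general member $D=D_0$. A general point of $D$ is then a general point of $Y$, and no line passes through it. The derivative $\partial_tF$ restricts to a non-zero section $\nu$ of $\cO_D(D)$. Its zero set $\beta$ is the \df{characteristic locus}.

\begin{lemma}\label{lem:char}
\leavevmode
\begin{enumerate}
\item $D$ is smooth outside $\beta$.
\item Let $\Sigma\subset D$ be a subvariety of dimension $\ge2$ through a general point of $D$ which is a hypersurface in its span, or let $\Sigma\subset D$ be a conic through such a point. Then $\Sigma\cap\beta=\emptyset$.
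\end{enumerate}
\end{lemma}

\begin{proof}
(1) By generic smoothness, a singular point of the general fiber $D$ is a singular point of $\cD$. At such a point $\partial_tF=0$.

(2) Consider the linear form $f'=\partial_t^kf_t|_{t=0}$. On $D$ it equals $k!\,h\nu^k$, so it does not vanish identically on $D$, nor on $\Sigma$. By the Leibniz rule, each term of $\partial_t^k(F^kh)$ contains $k$ factors $\partial_t^iF$, whose orders $i$ add up to at most $k$. At most $k/2$ of them have $i\ge2$, and the others vanish on $\beta$. So the divisor of $f'$ on $Y$ has multiplicity $\ge4$ at every point of $\beta$. A conic which is not contained in this divisor therefore misses $\beta$.

Now let $\Sigma$ be a hypersurface in its span. Its degree $d$ is at least $2$, since no line passes through a general point. The form $f'$ defines a hyperplane $H_0$ of the span. At $x\in\Sigma\cap\beta$ it vanishes on the tangent space of $Y$, hence on the Zariski tangent space of $\Sigma$. So $\Sigma$ is smooth at $x$, with tangent hyperplane $H_0$.

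Thus the partial derivatives of the equation of $\Sigma$ have no common zero on $\Sigma\cap\beta$, and they define a constant map there. Hence $\cO(d-1)$ is trivial on this projective set, which must be finite. But it is the zero set of a section of a line bundle on a variety of dimension $\ge2$. So it is empty.
\end{proof}

\subsection{Hyperplanes with degenerate contact}
Let $\bP^r$ be the span of $D$ and suppose that $r\ge m+1$, i.e.\ that $D$ has codimension $\ge2$ in it. Then $\cN_D$ is a projective bundle of positive fiber dimension over the smooth locus of $D$. So the Hessian divisor has components which dominate $D$. We call them \df{horizontal}.

\begin{proposition}\label{prop:contact}
Assume that $D$ is not cuspidal. Let $R$ be a horizontal component and $(x,H)\in R$ a general point. Then $H$ is tangent to $D$ along a subvariety $\Sigma$ through $x$ such that either
\begin{enumerate}
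\item $\Sigma$ has dimension $\ge2$ and is a hypersurface in its span, or
\item $\Sigma$ is a conic, and the kernel of the Hessian of $H|_D$ at $x$ is $T_x\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Sigma\subset D$ be the closure of the component through $(x,H)$ of the fiber of $\pi|_R$, and put $j=\dim\Sigma$. Positive dimensional fibers of $\pi$ lie in the Hessian divisor. So near $x$ the critical locus of $H|_D$ equals $\Sigma$. If $j=0$, then $x$ is an isolated degenerate critical point. As $x$ is a general point of $D$, this would make $D$ cuspidal. Hence $j\ge1$.

We bound the span of $\Sigma$ by Terracini's argument. The closure $Z$ of $\pi(R)$ has dimension $r-2-j$. Differentiating the relation $H(x)=0$ on $\cN_D$ gives $\dot H(x)=0$ for every tangent vector $(\dot x,\dot H)$. So all hyperplanes in the projective tangent space of $Z$ at $H$ pass through a general point of $\Sigma$, and therefore contain $\Sigma$. They cut out a $\bP^{j+1}$. Since $\Sigma$ is not linear, it is a hypersurface in its span. For $j\ge2$ we are in case (1).

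Let $j=1$. The kernel of $d(\pi|_R)$ at $(x,H)$ has dimension $1$, so the kernel of the Hessian has dimension $\le2$. By the splitting lemma, $H|_D$ has transversal type $A_{e-1}$ along a dense open subset of $\Sigma$, for some $e\ge2$. We can shrink this subset so that it lies in any given dense open subset of $D$.

If $e\ge3$, apply Lemma~\ref{lem:susp} to a quotient of linear forms with a non-degenerate critical point on $\Sigma$. This gives a function of kind (a) on $D$. If $e=2$ and $\deg\Sigma\ge3$, Lemmas~\ref{lem:curve} and~\ref{lem:susp} give a function of kind (a) or (b). In both cases $D$ would be cuspidal. So $e=2$ and $\Sigma$ is a conic, which is case (2).
\end{proof}

\section{The monodromy groups}

\subsection{Arbitrary odd dimension}

\begin{theorem}\label{thm:general}
Assume that $h^0(L)>\binom{5m+1}{m}$ and that $Y$ is not covered by lines. Assume also that $Y$ has Picard number $1$, or that $Y$ is covered neither by conics nor by surfaces contained in $3$-planes. Then $\Delta$ is complete. Consequently $\Gamma=O^{\#-}(V)$, and this group is infinite.
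\end{theorem}

\begin{proof}
Suppose that $\Delta$ is not complete. By Proposition~\ref{prop:alt} there is a divisor $D$ as in Section~\ref{sec:div}, and by Proposition~\ref{prop:cusp} it is not cuspidal. Through a general point of $D$ there passes a subvariety $\Sigma\subset D$ which is a conic, or a hypersurface of dimension $\ge2$ in its span. Indeed, if $D$ is a hypersurface in its span we take $\Sigma=D$, and otherwise we use Proposition~\ref{prop:contact}.

If $Y$ has Picard number $1$, then $D$ is ample and $\nu$ has a zero on $\Sigma$. This contradicts Lemma~\ref{lem:char}(2). The other hypothesis is contradicted directly, because a hypersurface of dimension $\ge2$ is covered by its sections with $3$-planes.

So $\Delta$ is complete and Theorem~\ref{thm:ebeling} applies. The group $\Gamma$ is infinite since its orbit $\Delta$ is.
\end{proof}

\subsection{Threefolds}
We use the following result of adjunction theory \cite{So}, \cite[Ch.~7]{BS}. If $m=3$ and $h^0(K_Y+L)>0$, there is a morphism $\sigma:Y\to Y'$, the blowup of a smooth threefold in finitely many points with exceptional divisor $E$, such that $L=\sigma^*L'-E$ with $L'$ ample and $K_{Y'}+L'$ semi-ample. Note that
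\[
K_Y+L=\sigma^*(K_{Y'}+L')+E .
\]

\begin{theorem}\label{thm:three}
Let $Y$ be a smooth projective threefold and $L$ a very ample line bundle with $h^0(L)>560$. Then $\Gamma=O^{\#-}(V)$. If $h^0(K_Y+L)=0$ this is a finite Weyl group, and otherwise $\Delta$ is complete.
\end{theorem}

\begin{proof}
\textbf{Step 1.} \emph{The case $h^0(K_Y+L)=0$.}

The adjunction sequence gives $p_g(X)\le h^1(K_Y)=h^{2,0}(Y)$, so all holomorphic $2$-forms on $X$ come from $Y$. Thus $V$ is primitive of type $(1,1)$, and hence negative definite. If $V\ne0$, then $\Delta$ is an irreducible root system of type $A$, $D$ or $E$ with root lattice $V$. Its Weyl group is precisely the group of isometries acting trivially on $V^*/V$.

\textbf{Step 2.} \emph{Reduction to a surface in a space of dimension $\ge4$.}

From now on $h^0(K_Y+L)>0$, and we suppose that $\Delta$ is not complete. A line or a conic $C$ through a general point of $Y$ is free, so $K_Y\cdot C\le-2$ \cite[II.3]{Ko}. Since $(K_Y+L)\cdot C\ge0$, the threefold is not covered by lines. As $560=\binom{16}{3}$, Propositions~\ref{prop:alt} and~\ref{prop:cusp} give a surface $D$ as in Section~\ref{sec:div} which is not cuspidal.

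Suppose that $D$ spans a $\bP^3$. By Lemma~\ref{lem:char}, applied to $\Sigma=D$, the locus $\beta$ is empty and $D$ is smooth. It is not covered by lines, so it has degree $\ge3$ and $h^0(K_D+L|_D)>0$. This contradicts Lemma~\ref{lem:surface}. Hence $D$ spans a $\bP^r$ with $r\ge4$.

\textbf{Step 3.} \emph{Through a general point $x\in D$ pass two conics of $D$ with different tangents.}

Let $\mathit{II}$ be the space of Hessians at $x$ of the tangent hyperplanes. It is a space of binary quadratic forms which contains a non-degenerate form. As $D$ is a surface, only case (2) of Proposition~\ref{prop:contact} can occur. So in each component of the set of hyperplanes with degenerate Hessian at $x$, the general member has a Hessian of rank $1$, whose kernel is tangent to a conic of $D$.

This excludes $\dim\mathit{II}=1$, for then the degenerate Hessians are zero. It proves the assertion if $\dim\mathit{II}=3$, and also if $\dim\mathit{II}=2$ and $\mathit{II}$ contains two non-proportional squares.

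In the remaining case $\mathit{II}=\langle y^2,yz\rangle$, and all Hessians vanish on the tangent vector of the conic $\Sigma$ which belongs to $y^2$. Every hyperplane tangent at $x$ then meets $\Sigma$ to order $\ge3$, and so contains it. Thus the tangent plane of $D$ at $x$ is the plane of $\Sigma$. The same holds at a general point of $\Sigma$. So every hyperplane tangent at $x$ is tangent along $\Sigma$, which is impossible since the general Hessian is non-degenerate.

\textbf{Step 4.} \emph{Conclusion.}

Let $\psi$ be the composition of $\sigma$ with the morphism, with connected fibers, defined by a large multiple of $K_{Y'}+L'$. A conic $\Sigma$ through a general point satisfies $(K_Y+L)\cdot\Sigma\le0$ and $E\cdot\Sigma\ge0$, so it is contracted by $\psi$. By Step~3, $\psi$ contracts $D$ to a point. As the surfaces $D_t$ sweep out $Y$, the image of $\psi$ is a point or a curve.

If it is a point, $Y'$ is a Fano threefold and $L'=-K_{Y'}$. Since $(-K_{Y'})^3\le64$ \cite{IP}, we get $h^0(L)\le h^0(-K_{Y'})\le35$, contrary to our assumption.

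So the image is a curve and $D$ is a general fiber of $\psi$. Hence $D$ is smooth and $K_D=K_Y|_D$. A non-zero section of $K_Y+L$ restricts to a non-zero section of $K_D+L|_D$. By Lemma~\ref{lem:surface}, $D$ is cuspidal, a contradiction.

Therefore $\Delta$ is complete, and Theorem~\ref{thm:ebeling} finishes the proof.
\end{proof}

\begin{corollary}\label{cor:roots}
Let $Y$ and $L$ be as in Theorem~\ref{thm:three}.
\begin{enumerate}
\item Monodromy diffeomorphisms of $X$ induce a subgroup of finite index in the group of isometries of $H^2(X,\bZ)/\text{torsion}$ which fix the classes coming from $Y$.
\item If $h^0(K_Y+L)>0$, every $v\in V$ with $v\cdot v=-2$ and $v\cdot V=\bZ$ is a vanishing cycle, and so is the class of a Lagrangian sphere in $X$.
\end{enumerate}
\end{corollary}

\begin{proof}
The group in (1) acts faithfully on the orthogonal complement of the classes coming from $Y$, and $V$ has finite index in this complement. So a subgroup of finite index preserves $V$ and embeds in $O(V)$, in which $\Gamma=O^{\#-}(V)$ has finite index. Part (2) follows from Theorem~\ref{thm:ebeling}(1), since vanishing cycles are represented by Lagrangian spheres.
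\end{proof}

\end{document}
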